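\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\renewcommand{\SS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cli}[prop]{Claim}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}
\allowdisplaybreaks

\title{\bf Soliton resolution at characteristic points for the subconformal semilinear wave equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the characteristic blow-up points of the focusing wave equation with a subconformal power in dimension $N\ge2$, with no symmetry, sign or smallness condition. Outside a set of Hausdorff dimension at most $N-2$, which is countable when $N=2$, soliton resolution holds in continuous time. At a characteristic point outside this set, the solution splits into $k\ge2$ solitons with alternate signs. Their centers lie on one geodesic of hyperbolic space, have a fixed center of mass, and separate according to the one-dimensional logarithmic law. The blow-up surface has a corner with two light-like faces there. The points with $k$ solitons lie locally on a $C^1$ hypersurface. For $k=2$ they fill such a hypersurface, which persists under perturbation of the data. The bound $N-2$ is sharp. For $N\ge4$ we make a local integrability assumption, which holds for classical solutions.
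\end{abstract}

\section{Introduction}

We are interested in real-valued solutions of the semilinear wave equation
\begin{equation}\label{nlw}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\qquad (u,\partial_tu)(0)\in H^1_{\rm loc,u}\times L^2_{\rm loc,u}(\R^N),
\end{equation}
where the subscript denotes uniformly local spaces, in the subconformal range
\[
N\ge2,\qquad 1<p<\frac{N+3}{N-1}.
\]
The Cauchy problem is locally well posed, and non-global solutions exist by Levine \cite{L}. Such a solution lives on a domain $D=\{(t,x)\mid 0\le t<T(x)\}$, where $T$ is $1$-Lipschitz (see Alinhac \cite{A}). Throughout, $u$ is a blow-up solution such that
\[
(H)\qquad u\in L^{2p}_{\rm loc}(D).
\]
By the Sobolev embedding, $(H)$ is automatic when $N=2$ or $p\le\frac N{N-2}$, hence in the whole subconformal range when $N\le3$. It also holds for classical solutions in any dimension.

A point $x_0$ is non-characteristic if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$, and characteristic otherwise. We write $\RR$ and $\SS$ for these two sets.

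\medskip
When $N=1$, blow-up was fully described by Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} and C\^ote and Zaag \cite{CZ}. In similarity variables, the solution converges to one soliton at a point of $\RR$. At a point of $\SS$, it splits into $k\ge2$ solitons with alternate signs and a fixed center of mass, and the blow-up curve has a corner with slopes $\pm1$. Every $k$ and every center of mass occur. Hamza and Zaag \cite{HZ} obtained this last fact for perturbed equations, and Azaiez, Jendrej and Zaag \cite{AJZ} treated complex-valued solutions.

When $N\ge2$, much less is known; see the recent survey \cite{Z}. Caffarelli and Friedman \cite{CF} gave conditions on the data under which $\SS$ is empty. The blow-up rate was found in \cite{MZ03,MZ05}. The blow-up surface is $C^1$ near a non-characteristic point where the profile is a soliton \cite{MZ15,MZ16}, and Kadar and Li \cite{KL} recently studied this regime in high regularity. To our knowledge, characteristic points have been described only for radial solutions away from the origin \cite{MZ11} and in one symmetric example \cite{MZ18}. The obstacle pointed out in \cite{MZ15} is that self-similar solutions are not classified, and sign-changing ones do exist (see \cite{BS}). The following question, raised in \cite{MZ15} for the geometry of $\SS$, is our subject:
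\begin{center}
\it Does the one-dimensional description of characteristic points\\ hold for general solutions in higher dimensions?
\end{center}

To state the answer, we use similarity variables which respect the Lorentz group. For $X=(X^0,\vec X)\in\R^{1+N}$, let $\la X,Z\ra=-X^0Z^0+\vec X\cdot\vec Z$. Let $\HH=\{\omega\mid\la\omega,\omega\ra=-1,\ \omega^0>0\}$ be the hyperbolic space, with origin $o=(1,0)$ and distance given by $\cosh d(\omega,z)=-\la\omega,z\ra$. We set
\[
a=\frac2{p-1},\qquad \alpha=a-\frac{N-1}2>0,\qquad Y_x=(T(x),x).
\]
Fix $t_0>0$ below the local existence time of all data near those of $u$. Fix a smooth $\chi(t)\in[0,1]$ equal to $0$ for $t\le t_0/2$ and to $1$ for $t\ge t_0$, and extend $\tilde u=\chi u$ by zero to $t<0$. For $Y\in\overline D$, define
\begin{equation}\label{defv}
v_Y(s,\omega)=e^{-as}\,\tilde u(Y-e^{-s}\omega),\qquad s\in\R,\ \omega\in\HH,
\end{equation}
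and write $v_x$ when $Y=Y_x$. With a dot for $\partial_s$, $v=v_Y$ solves the damped Klein--Gordon equation
\begin{equation}\label{eqv}
\ddot v+2\alpha\dot v+Av=f(v)+g,\qquad A=-\Delta_\HH+a(a+1-N),
\end{equation}
where $g$ comes from the cut-off and decays exponentially. The solitons are the stationary solutions
\[
Q_z(\omega)=\kappa_0\big(\cosh d(\omega,z)\big)^{-a},\qquad z\in\HH,\quad \kappa_0^{p-1}=a(a+1).
\]
They are the Lorentz transforms of the ODE solution $\kappa_0(-t)^{-a}$. In the flat similarity variables of Merle and Zaag, $Q_z$ is the soliton $\kappa(\vec z/z^0,\cdot)$.

Given $k\ge1$, we define $\bar\zeta_1(s),\dots,\bar\zeta_k(s)$ by
\begin{equation}\label{zbar}
\sum_{i=1}^k\bar\zeta_i=0,\qquad e^{-a(\bar\zeta_{i+1}-\bar\zeta_i)}=\frac{i(k-i)}{2ac_1s},\qquad c_1=\frac{a\,4^a}{\int_\R|(\cosh^{-a})'|^2}.
\end{equation}
Thus $\bar\zeta_i(s)=(i-\frac{k+1}2)\frac{p-1}2\log s+\text{const}$. As in \cite{CZ}, this is an explicit solution of
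\[
\dot\zeta_i=c_1\big(e^{-a(\zeta_i-\zeta_{i-1})}-e^{-a(\zeta_{i+1}-\zeta_i)}\big),\qquad \zeta_0=-\infty,\ \zeta_{k+1}=+\infty.
\]
We denote by $\MM_k$ the set of all $x$ for which there are a sign $\sigma$ and a unit speed geodesic $\gamma=\gamma_x$ of $\HH$ such that
\begin{equation}\label{profile}
\Big\|v_x(s)-\sigma\sum_{i=1}^k(-1)^{i+1}Q_{\gamma(\bar\zeta_i(s))}\Big\|_{H^1(\HH)}+\|\dot v_x(s)\|_{L^2(\HH)}\to0\quad\text{as }s\to\infty.
\end{equation}
The point $\gamma(0)$ is the center of mass. If $k=1$, then \eqref{profile} says that $v_x(s)\to\sigma Q_{\gamma(0)}$, and we call $\sigma$ the sign of $x$. If $k\ge2$, then $\gamma$ is unique up to orientation, since the distance between two geodesics is convex. Its end points are the distinct unit vectors $e_\pm(x)=\lim_{\zeta\to\pm\infty}\vec\gamma(\zeta)/\gamma^0(\zeta)$. Our main result is the following.

\begin{thm}[\bf Soliton resolution outside a set of codimension two]\label{th1}
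The set
\[
\Sigma=\R^N\setminus\bigcup_{k\ge1}\MM_k
\]
has Hausdorff dimension at most $N-2$, and is at most countable if $N=2$. Moreover, $\MM_1\subset\RR$ and $\MM_k\subset\SS$ for $k\ge2$. In particular, \eqref{profile} holds with some $k\ge2$ at every characteristic point outside $\Sigma$.
\end{thm}

\begin{nb}
The bound $N-2$ is sharp. Let $u$ be odd in $x_1$ and in $x_2$, and suppose that a point with $x_1=x_2=0$ belongs to $\MM_k$. Each of the two reflections sends every soliton to one of opposite sign. So $k\ge2$, and both reflections reverse $\gamma$. Then $\gamma'(0)$ is normal to both mirrors, which is impossible. Hence $\{x_1=x_2=0\}\subset\Sigma$. At points of $\Sigma$ we only obtain a decomposition along sequences of times, with unknown profiles.
\end{nb}

\begin{nb}
Every $k$ occurs. View a $k$-soliton solution of \cite{CZ} as a function on $\R^N$. It has a hyperplane of characteristic points which are all alike, so they belong to some $\MM_{k'}$. Evaluating the first integral in \eqref{change} below over $\{t<T(x)-e^{-s}\}$ in both systems of variables, and letting $s\to\infty$, gives $k'=k$.
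\end{nb}

\begin{nb}
If $N=2$ and $u$ is odd across a line, no point of that line is in $\MM_1$. By Theorem \ref{th1}, all but countably many of its points are characteristic. This disagrees with the assertion in \cite[Theorem 1]{MZ18} that the edges of the pyramid constructed there consist of non-characteristic points. We have not located the source of the disagreement in that paper, and we use nothing from it. The construction of four solitons at the apex is not affected.
\end{nb}

The next statement gives the shape of the blow-up surface and of the sets $\MM_k$. Item (i) is the counterpart in our variables of the main result of \cite{MZ15}.

\begin{thm}[\bf Geometry of the blow-up surface]\label{th2}\ \\
(i) $\MM_1$ is open. On it, the sign is locally constant, $T$ is $C^1$, and $\nabla T=\vec\gamma(0)/\gamma^0(0)$.\\
(ii) If $x\in\MM_k$ with $k\ge2$, then
\begin{equation}\label{corner}
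T(x+h)=T(x)+\min\big(e_+(x)\cdot h,\ e_-(x)\cdot h\big)+o(|h|)\quad\text{as }h\to0.
\end{equation}
(iii) For $k\ge2$, the geodesic $\gamma_x$ (up to orientation) and the center of mass are continuous on $\MM_k$. The set $\MM_k$ is locally closed. Near each of its points, it is contained in a $C^1$ hypersurface of $\R^N$ which is normal to $e_+-e_-$ along $\MM_k$.
\end{thm}

Thus $\SS\setminus\Sigma$ is covered by countably many $C^1$ hypersurfaces. With two solitons, we can say more.

\begin{thm}[\bf Structure and stability of two-soliton points]\label{th3}
Let $x_0\in\MM_2$.\\
(i) Near $x_0$, $\MM_2$ is a $C^1$ hypersurface. Its two sides are contained in $\MM_1$ and carry opposite signs.\\
(ii) Assume that $N=2$ or $p\le\frac N{N-2}$, and let $B$ be a small enough open ball centered at $x_0$. For all data close enough to those of $u$ in $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$, the solution blows up, $B\subset\MM_1\cup\MM_2$, and $B\cap\SS=B\cap\MM_2$ is a non-empty $C^1$ hypersurface, closed in $B$.
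\end{thm}

The passage from a light cone to hyperbolic space is classical (see Tataru \cite{T}). On $\R^N$, equation \eqref{eqv} has a large literature. We mention Burq, Raugel and Schlag \cite{BRS} for radial solutions, C\^ote, Martel and Yuan \cite{CMY} for $N=1$, C\^ote, Martel, Yuan and Zhao \cite{CMYZ} for two solitons, and Ishizuka \cite{I} for three. Our modulation estimates follow the pattern of these works and of \cite{MZ12a}. We do not prove soliton resolution for an individual solution of \eqref{eqv}. Instead, we use that all the $v_x$ come from the same function $u$. The proof has two steps.

\medskip
- We show that if $v_x(s_n)$ approaches a sum of solitons centered on a geodesic along \emph{one} sequence $s_n\to\infty$, then \eqref{profile} holds (Section \ref{secdyn}). A chain of solitons which repel each other tends to bend. Alignment is therefore stable \emph{backward} in time, and we propagate it from $s_n$ down to a fixed time.

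- We show that such a sequence exists outside a set of dimension $N-2$ (Section \ref{secdim}). This is a dimension reduction in the spirit of Federer \cite{F} and of Cheeger and Naber \cite{CN}. The new difficulty is that the solitons live in Lorentz frames which diverge from each other. We handle it by measuring distances in all these frames at once.

\medskip
Section \ref{secsim} contains the preliminary bounds, and Section \ref{secgeo} the proofs of the three theorems.

\section{Similarity variables on hyperboloids}\label{secsim}

In this section, we bound $v_Y$ and define the limiting energy at a blow-up point.

Let $\CC(Y)=\{Y-e^{-s}\omega\}$ be the open backward light cone with vertex $Y$, and let $\tau_Y=e^{-s}$ on it. Since $dX=e^{-(N+1)s}ds\,d\omega$, we have over corresponding regions
\begin{equation}\label{change}
\iint|v_Y|^{p+1}=\int|\tilde u|^{p+1}\tau_Y^{2\alpha}dX,\qquad
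\iint\dot v_Y^2=\int\big|(X-Y)\cdot\partial\tilde u+a\tilde u\big|^2\tau_Y^{2\alpha-2}dX,
\end{equation}
where $Z\cdot\partial$ is the derivative in the direction $Z$.

We have $\partial_t^2\tilde u-\Delta\tilde u=f(\tilde u)+G$, with $G=\chi''u+2\chi'\partial_tu+(\chi-\chi^p)f(u)$. By $(H)$, $G\in L^2_{\rm loc}$, and it is supported in $t\le t_0$. We fix $M$ and consider only vertices with $Y^0\le M$ and $\|G\|_{L^2(\CC(Y))}\le M$. For $M$ large, this covers any given bounded part of $\overline D$. Constants $c,C>0$ depend only on $N,p,M$. The function $v_Y(s)$ is supported in $\{\omega^0\le Me^s\}$, and it vanishes for $s\le-\log M$. The forcing term is $g=e^{-(a+2)s}G(Y-e^{-s}\omega)$. It satisfies $\int e^{(2\alpha+2)s}\|g\|_2^2ds\le M^2$, hence
\begin{equation}\label{gdecay}
\int_\R\|g\|_2^2\le C,\qquad \Big(\int_s^\infty\|g\|_2^2\Big)^{1/2}+\int_s^\infty\|g\|_2\le Ce^{-s}\quad(s\ge0).
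\end{equation}

Since $-\Delta_\HH\ge\frac{(N-1)^2}4$, we have $A\ge\alpha^2$. So $\|v\|_H^2=(Av,v)$ defines a norm on $H=H^1(\HH)$; here $(\cdot,\cdot)$ is the $L^2$ pairing. By $(H)$, $f(v)+g$ belongs to $L^2_{\rm loc}(\R;L^2)$ and depends continuously on $Y$ in this space. The linear energy estimate shows that $(v_Y,\dot v_Y)(s)$ is continuous in $(Y,s)$ with values in $H\times L^2$. Moreover,
\begin{equation}\label{dE}
\dot E=-2\alpha\|\dot v\|_2^2+(g,\dot v),\quad\text{where }E=\tfrac12\|\dot v\|_2^2+I(v),\quad I(v)=\tfrac12\|v\|_H^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1}.
\end{equation}

\begin{prop}[Uniform bound]\label{bound}
For $Y\in\overline D$ and $s\in\R$, we have $\|v_Y(s)\|_H+\|\dot v_Y(s)\|_2\le C$.
\end{prop}
\begin{proof}
We adapt the arguments of \cite{L,AM,MZ03}. Let $m=\frac12\|v\|_2^2$ and $K=2\alpha\int_{-\infty}^s\|\dot v\|_2^2$. By \eqref{dE}, $|E+K|\le C\sqrt K$. Multiplying \eqref{eqv} by $v$, we get
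\begin{equation}\label{virial}
\begin{aligned}
\ddot m+2\alpha\dot m&=\tfrac{p+3}2\|\dot v\|_2^2+\tfrac{p-1}2\|v\|_H^2-(p+1)E+(g,v)\\
&\ge\tfrac{p+3}2\big(\|\dot v\|_2^2+K\big)+\tfrac{p-1}4\|v\|_H^2-C-C\|g\|_2^2.
\end{aligned}
\end{equation}
The function $h=m+2\alpha\int_{-\infty}^sm$ satisfies $\dot h^2\le2h(\|\dot v\|_2^2+K)$, by Cauchy--Schwarz. Suppose that $K$ exceeds a large constant at some time. From then on, $\tilde h=h+C\int_{-\infty}^s\int_{-\infty}^{s'}\|g\|_2^2$ satisfies $\ddot{\tilde h}\ge\frac{p+7}4(\|\dot v\|_2^2+K)$. So $\dot h\to\infty$, while $\dot{\tilde h}-\dot h$ is bounded. Hence $\tilde h\ddot{\tilde h}\ge\beta\dot{\tilde h}^2$ for large $s$, with some $\beta>1$. Then $\tilde h^{1-\beta}$ is positive, concave and strictly decreasing on a half-line, which is absurd. Thus $K+|E|\le C$, and $m$ grows at most linearly.

By \eqref{virial}, for a small $\lambda>0$ the function $\phi=\dot m+(2\alpha+\lambda)m$ satisfies $\dot\phi\ge\lambda\phi-C-C\|g\|_2^2$. Since $m$ does not grow exponentially, $\phi\le C$, and so $m\le C$. Integrating \eqref{virial} against a smooth cut-off in $s$, we obtain $\int_s^{s+1}\|v\|_H^2\le C$. Since $E\ge-C$, also $\int_s^{s+1}\|v\|_{p+1}^{p+1}\le C$. With $r=\frac{p+3}2$, we have $|\frac d{ds}\|v\|_r^r|\le C\|v\|_{p+1}^{(p+1)/2}\|\dot v\|_2$, so $\|v\|_r\le C$.

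We now interpolate between $L^r$ and $L^{r'}$, where $r'=\frac{2N}{N-2}$ ($r'$ is large if $N=2$). This gives $\|v\|_{p+1}^{p+1}\le C\|v\|_H^{\beta'}$ with $\beta'=\frac{r'(p-1)}{2r'-p-3}$. As $p$ is subconformal, $\beta'<2$, and $E\le C$ concludes the proof.
\end{proof}

We call $V\in H$ \emph{stationary} if $AV=f(V)$. Its self-similar extension is the solution $U$ of the wave equation on $\CC(0)$ given by $U(-e^{-s}\omega)=e^{as}V(\omega)$. A vector $Z$ is an \emph{invariant direction} of $V$ if $Z\cdot\partial U=0$. We set $E_0=I(Q_o)$. The following facts are proved in Appendix \ref{appstat}.

\begin{prop}[Stationary solutions]\label{stat}
Let $V\ne0$ be stationary.\\
(i) Either $V=\pm Q_z$ for some $z$, or $I(V)\ge2E_0$.\\
(ii) The kernel of $A-f'(Q_z)$ in $H$ consists of the derivatives $\psi_{z,\xi}$ of $Q_z$ with respect to $z$ in the directions $\xi\in T_z\HH$.\\
(iii) Every non-zero invariant direction $Z$ of $V$ satisfies $\la Z,Z\ra>0$. If $V$ has $N-1$ independent invariant directions, then $V=\pm Q_z$, with $z$ orthogonal to them for $\la\cdot,\cdot\ra$.
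\end{prop}

Covering $\HH$ by unit balls with bounded overlap, we get
\begin{equation}\label{lions}
\|V\|_{p+1}^{p+1}\le C\|V\|_H^2\,\sup_z\|V\|_{L^{p+1}(B(z,1))}^{p-1}.
\end{equation}
So there is $\mu>0$ such that each stationary $V\neq0$ satisfies $\|V\|_{L^{p+1}(B(z,1))}>2\mu$ for some $z$. Below, $\Lambda$ always denotes an element of $SO^+(1,N)$. The next lemma is standard; see \cite[Theorem 3.3]{BS}.

\begin{lem}[Palais--Smale sequences]\label{PS}
Let $V_n$ be bounded in $H$, with $I'(V_n)\to0$ in $H^*$. Along a subsequence, $V_n-\sum_{j=1}^kV^j\circ\Lambda_{j,n}^{-1}\to0$ in $H$ and $I(V_n)\to\sum_jI(V^j)$. Here $k\ge0$, the $V^j\ne0$ are stationary, and $d(\Lambda_{i,n}o,\Lambda_{j,n}o)\to\infty$ for $i\ne j$.
\end{lem}
\begin{proof}
We have $\|V_n\|_H^2=\|V_n\|_{p+1}^{p+1}+o(1)$. If $V_n\not\to0$, then by \eqref{lions} some $V_n\circ\Lambda_{1,n}$ has a weak limit $V^1\ne0$, which is stationary. By the Brezis--Lieb lemma, $V_n-V^1\circ\Lambda_{1,n}^{-1}$ satisfies the same hypotheses, and $I$ is lowered by $I(V^1)+o(1)\ge E_0+o(1)$. We repeat the extraction. It stops after finitely many steps.
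\end{proof}

For $x\in\R^N$ and $s\ge0$, we introduce
\[
\NN_x=\|\dot v_x\|_2+\|I'(v_x)\|_{H^*}+e^{-s},\qquad
\FF_x=E+\nu\big(A^{-1}I'(v_x),\dot v_x\big)+C\!\int_s^\infty\!\|g\|_2^2+e^{-2s},
\]
where $\nu>0$ is small and $C$ is large. This correction of the energy goes back to Haraux and Jendoubi \cite{HJ}.

\begin{prop}[A Lyapunov functional]\label{lyap}\ \\
(i) $\dot\FF_x\le-c\NN_x^2$. The limit $\Theta(x)=\lim_{s\to\infty}\FF_x(s)$ is upper semicontinuous, and the excess $\XX_x=\FF_x-\Theta(x)$ satisfies $\XX_x(s)\ge c\int_s^\infty\NN_x^2$.\\
(ii) If $\XX_{x_n}(s_n-1)\to0$, then $\NN_{x_n}(s_n)\to0$.
\end{prop}
\begin{proof}
(i) The derivative of $(A^{-1}I'(v),\dot v)$ is
\[
\|\dot v\|_2^2-(\dot v,f'(v)A^{-1}\dot v)-\|I'(v)\|_{H^*}^2+(A^{-1}I'(v),g-2\alpha\dot v).
\]
As $A^{-1}$ maps $L^2$ into $H^2$ and $p$ is Sobolev subcritical, H\"older's inequality gives $\|f'(v)A^{-1}\dot v\|_2\le C\|\dot v\|_2$. With \eqref{dE}, this proves the differential inequality. Finally, $\FF_x(s)$ is bounded, and $\Theta$ is a decreasing limit of continuous functions.

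(ii) We have $s_n\to\infty$, and $\NN(s_n')\to0$ for some $s'_n\in[s_n-1,s_n]$. The difference $h_n=v(s_n)-v(s_n')$ is bounded in $H$ and tends to $0$ in $L^2$, hence in $L^{p+1}$. Therefore
\[
E(s_n)-E(s_n')=\tfrac12\|\dot v(s_n)\|_2^2+\tfrac12\|h_n\|_H^2+(I'(v(s_n')),h_n)+o(1).
\]
The left side tends to $0$ by \eqref{dE}. So $\dot v(s_n)\to0$ in $L^2$ and $h_n\to0$ in $H$.
\end{proof}

In particular $\NN_x(s)\to0$ and $E(s)\to\Theta(x)$. We measure smallness through
\[
\eta_x(s)=\XX_x(s/2)+\sup_{s'\ge s/2}\NN_x(s').
\]
This quantity decreases to $0$ and is at least $e^{-s/2}$. By (ii), it is small as soon as $\XX_x(s/4)$ is, uniformly in $x$. Since $\FF_x(s)$ is continuous in $x$, it follows that
\begin{equation}\label{unif}
x_n\to x\ \text{ and }\ \liminf\Theta(x_n)\ge\Theta(x)\quad\Longrightarrow\quad\lim_{s\to\infty}\limsup_{n\to\infty}\eta_{x_n}(s)=0.
\end{equation}

\begin{prop}[Non-degeneracy at every point]\label{nondeg}
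For all $x\in\R^N$, we have $\Theta(x)\ge E_0$ and $P(x):=\int_{\CC(Y_x)}|\tilde u|^{p+1}\tau_{Y_x}^{2\alpha}dX=\infty$.
\end{prop}
\begin{proof}
By Lemma \ref{PS}, $\Theta(x)=0$ or $\Theta(x)\ge E_0$. In the second case, $\|v_x(s)\|_{p+1}$ has a positive limit, so $P(x)=\infty$ by \eqref{change}. In the first case, $v_x(s)\to0$ in $H$. Then $\|v_x\|_H\le2\|I'(v_x)\|_{H^*}$ for large $s$, so
\begin{equation}\label{integrable}
\int^\infty\big(\|v_x\|_H^2+\|\dot v_x\|_2^2\big)ds<\infty,
\end{equation}
and $P(x)<\infty$.

The first case does not occur for $x\in\RR$. Indeed, let $w_x(y,s')=e^{-as'}u(T(x)-e^{-s'},x+e^{-s'}y)$. By \cite[Corollary 3.2]{MZ16}, for $x\in\RR$ the quantity
\[
W(s')=\int_{|y|<1}\big(w_x^2+|\nabla w_x|^2-(y\cdot\nabla w_x)^2+(\partial_{s'}w_x)^2\big)(1-|y|^2)^\alpha dy
\]
is bounded from below by a positive constant. With $y=-\vec\omega/\omega^0$ and $s'$ large, we have $w_x=(\omega^0)^av_x(s'+\log\omega^0,\omega)$. Moreover, $(1-|y|^2)^\alpha dy=(\omega^0)^{-2a-2}d\omega$ and $|\nabla w|^2-(y\cdot\nabla w)^2=(\omega^0)^2|\nabla_\HH w|^2$. Since $|\nabla_\HH\log\omega^0|\le1$, \eqref{integrable} would give $\int^\infty W<\infty$.

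Suppose now that $\Theta(x)=0$ for some $x$. For $\frac12<\lambda<1$, let $x_\lambda$ minimize $y\mapsto T(y)+\lambda|y-x|$. Then $T(y)\ge T(x_\lambda)-\lambda|y-x_\lambda|$ for all $y$, so $x_\lambda\in\RR$ and $\Theta(x_\lambda)\ge E_0$. As $\lambda\to1$, the $x_\lambda$ have a limit point $x_1$ with $T(x_1)+|x_1-x|\le T(x)$, and $\Theta(x_1)\ge E_0$ by semicontinuity. But $\CC(Y_{x_1})\subset\CC(Y_x)$, and $\tau_{Y_{x_1}}\le\tau_{Y_x}$ on the smaller cone. Hence $P(x_1)\le P(x)<\infty$, a contradiction.
\end{proof}

\section{Dynamics near a sum of aligned solitons}\label{secdyn}

In this section, we show that alignment along one sequence of times implies \eqref{profile}.

Given signs $\sigma_i$ and centers $z_i\in\HH$ for $1\le i\le k$, we write
\[
R=\sum_i\sigma_iQ_{z_i},\qquad d_{ij}=d(z_i,z_j),\qquad J=\sum_{i<j}e^{-ad_{ij}},\qquad n_{ij}=\frac{z_j-z_i\cosh d_{ij}}{\sinh d_{ij}}.
\]
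Thus $n_{ij}$ is the unit tangent vector at $z_i$ pointing to $z_j$. By \eqref{overlap} below, $\|R\|_H^2=k\|Q_o\|_H^2+O(J)$, so only $k\le C$ will occur. We say that $v=v_x$ is \emph{modulated} at time $s$ if $v=R+q$ with $\|q\|_H+\|\dot v\|_2+J\le\varepsilon_0$ and
\begin{equation}\label{ortho}
\big(q+\tfrac1{2\alpha}\dot v,\ \psi_{z_i,\xi}\big)=0\quad\text{for all $i$ and all }\xi\in T_{z_i}\HH.
\end{equation}
Here $\varepsilon_0$ is a small constant. If $\|v-R\|_H+\|\dot v\|_2+J$ is small, the implicit function theorem yields \eqref{ortho} after moving the centers by $O(\|v-R\|_2+\|\dot v\|_2)$. The resulting centers are unique up to labels, and they are $C^1$ functions of $v+\frac1{2\alpha}\dot v\in H^*$.

\begin{prop}[Dynamics of the parameters]\label{param}
There is $0<\delta\le\min(\frac12,\frac1a)$ such that, while $v$ is modulated,
\begin{gather}
\|q\|_H\le C(\NN+J^{\frac12+\delta}),\qquad I(v)\le kE_0+C(J+\|q\|_H^2),\label{estq}\\
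\Big|\sum_{j\ne i}\sigma_i\sigma_je^{-ad_{ij}}n_{ij}\Big|\le C(\NN+J^{1+\delta}),\label{estforce}\\
\Big|\dot z_i-c_1\sum_{j\ne i}\sigma_i\sigma_je^{-ad_{ij}}n_{ij}\Big|\le Cr,\qquad\text{where }r=\NN^2+J^{1+\delta}+\|g\|_2.\label{estz}
\end{gather}
\end{prop}
The proof is left to Appendix \ref{appdyn}.

\medskip
Given a geodesic $\gamma$, we write $z_i=(1+|z_i^\perp|^2)^{1/2}\gamma(\zeta_i)+z_i^\perp$, where $z_i^\perp$ is orthogonal to the $2$-plane of $\R^{1+N}$ containing $\gamma$. We label the centers so that $\zeta_1\le\dots\le\zeta_k$, and we set
\[
\theta=\max_i|z_i^\perp|,\qquad L_i=d_{i,i+1},\qquad F_i=-\sigma_i\sigma_{i+1}e^{-aL_i},\qquad F_0=F_k=0.
\]
So $F_i>0$ when the $i$-th pair of neighbors has opposite signs.

\begin{lem}[The system near a geodesic]\label{aligned}
There is $\theta_0>0$ such that, while $v$ is modulated and $\theta\le\theta_0$, we have $J+\|q\|_H^2\le C\NN$ and
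\begin{align}
\dot\zeta_i&=c_1(F_{i-1}-F_i)+O(\theta^2J+r),\label{eqzeta}\\
\dot z_i^\perp&=c_1(F_{i-1}+F_i)z_i^\perp+O(r),\label{eqperp}\\
\dot L_i&=c_1(2F_i-\varkappa_iF_{i-1}-\varkappa_{i+1}F_{i+1})+O(r),\qquad\text{with }\varkappa_i\in[0,1].\label{eqL}
\end{align}
\end{lem}
\begin{proof}
We have $d_{ij}=|\zeta_i-\zeta_j|+O(\theta^2)$. So pairs which are not neighbors contribute $O(J^2)$, and
\[
\dot z_i=-c_1(F_in_{i,i+1}+F_{i-1}n_{i,i-1})+O(r).
\]
The formula for $n_{ij}$ gives $\la n_{i,i\pm1},\gamma'(\zeta_i)\ra=\pm1+O(\theta^2)$ and $n_{ij}^\perp=-z_i^\perp+O(e^{-d_{ij}})$. Since $e^{-d_{ij}}\le J^\delta$, we get \eqref{eqzeta} and \eqref{eqperp}. Next, $\dot L_i=-\la\dot z_i,n_{i,i+1}\ra-\la\dot z_{i+1},n_{i+1,i}\ra$. This is \eqref{eqL}, with $\varkappa_i=-\la n_{i,i-1},n_{i,i+1}\ra\in[1-C\theta^2,1]$. Finally, \eqref{estforce} gives $|F_i-F_{i-1}|\le C(\NN+J^{1+\delta}+\theta^2J)$. As $F_0=0$ and $J\le C\max|F_i|$, we obtain $J\le C\NN$ if $\theta_0$ and $\varepsilon_0$ are small. The bound on $q$ follows from \eqref{estq}.
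\end{proof}

For $V\in H$, let $\Xi(V)$ be the infimum of $\|V-R\|_H+J$ over all $k\ge1$, all signs, and all centers lying on a common geodesic. Note that $\Xi$ is $1$-Lipschitz.

\begin{prop}[Rigidity of aligned configurations]\label{rigid}
If $\liminf_{s\to\infty}\Xi(v_x(s))=0$, then $x\in\MM_k$ for some $k\ge1$, and $\Theta(x)=kE_0$.

Moreover, there is $\eta_0>0$ with the following property. If $x\in\MM_k$ and $\eta_x(s_0)\le\eta\le\eta_0$, then $v_x$ is modulated on $[s_0,\infty)$ with alternate signs, and in the coordinates of $\gamma_x$,
\begin{equation}\label{quant}
\XX_x+J\le Cb,\qquad\theta+\Big|\sum_i\zeta_i\Big|\le Cb^\delta,\qquad\|q\|_H\le C\eta^{1/2},
\end{equation}
where $b(s)=(\eta^{-1}+s-s_0)^{-1}$.
\end{prop}
\begin{proof}
Fix $s_0$ with $\eta_x(s_0)\le\eta\le\eta_0$. By assumption, there are times $s_n\to\infty$ and geodesics $\gamma_n$ such that $v$ is modulated at $s_n$, with $k$ and the signs independent of $n$, and $\|q\|_H+J+\theta\to0$ at these times. In particular $\Theta(x)=kE_0$.

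Fix a large $n$ and use the coordinates of $\gamma_n$. After time $s_0$ we have $\NN\le\eta_0$. By Lemma \ref{aligned}, if $\eta_0$ is small, the modulation can be continued in both directions within $[s_0,\infty)$ as long as $\theta\le\theta_0$. Let $[s_*,s_n]$ be the largest subinterval of $[s_0,s_n]$ on which $v$ is modulated with $\theta\le\theta_0/2$. Let $b_*(s)=(\eta^{-1}+s-s_*)^{-1}$.

\medskip
{\bf Step 1: Decay of the interactions.} On $[s_*,s_n]$, \eqref{estq}, \eqref{gdecay} and Lemma \ref{aligned} give
\[
\XX=\FF-kE_0\le C(J+\|q\|_H^2+\NN^2)\le C\NN.
\]
Hence $\dot\XX\le-c\XX^2$, and so $\XX\le Cb_*$.

We claim that $J\le C\XX$ on this interval. Let $k\geq2$, $s\in[s_*,s_n]$ and $J_0=J(s)$, and consider the interval $[s,s+c_2/J_0]$. As long as $J\le2J_0$ and $\theta\le\theta_0$ there, \eqref{estz} shows that each center has moved by at most $C(c_2+\eta)$. So if $c_2$ and $\eta_0$ are small, we have $\theta\le\theta_0$ and $J_0/2\le J\le2J_0$ on the whole interval. Therefore
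\[
\XX(s)\ge c\int_s^{s+c_2/J_0}\NN^2\ge c\int_s^{s+c_2/J_0}J^2\ge cJ_0,
\]
as claimed. Using also \eqref{gdecay} and $e^{-s}\le\eta e^{s_*-s}\le b_*(s)$, we conclude that
\begin{equation}\label{step1}
\XX(s)+J(s)\le Cb_*(s),\qquad\int_s^{s_n}r\le Cb_*(s)^\delta\qquad\text{for }s\in[s_*,s_n].
\end{equation}

{\bf Step 2: Neighbors with the same sign.} Suppose that there are such neighbors, and let $L_*$ be the smallest of the corresponding $L_i$. At an index where this minimum is reached, $F_i=-e^{-aL_*}$ and $-F_{i\pm1}\le e^{-aL_*}$. By \eqref{eqL}, $\dot L_*\le Cr$ almost everywhere. With \eqref{step1}, this gives
\begin{equation}\label{step2}
e^{-aL_*(s)}\le Ce^{-aL_*(s_n)}\le Cb_*(s_n)\le\frac C{s_n-s_*}\qquad\text{for }s\in[s_*,s_n].
\end{equation}
In all cases, the negative parts of the $F_i$ therefore satisfy $\int_{s_*}^{s_n}(F_i)_-\le C$.

\medskip
{\bf Step 3: Backward stability of the alignment.} By \eqref{eqperp},
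\[
\frac d{ds}|z_i^\perp|\ge-c_1\big((F_{i-1})_-+(F_i)_-\big)|z_i^\perp|-Cr.
\]
We apply Gronwall's lemma backward from $s_n$. By Steps 1 and 2,
\[
\theta(s)\le C\theta(s_n)+Cb_*(s)^\delta\qquad\text{on }[s_*,s_n].
\]
This is less than $\theta_0/4$ if $\eta_0$ is small and $n$ is large. Hence $s_*=s_0$ and $b_*=b$.

Now let $n\to\infty$. We find that $v$ is modulated on $[s_0,\infty)$. Along a subsequence, the labels do not depend on $n$. The $\gamma_n$ pass within a bounded distance of $z_1(s_0)$, so we may assume that they converge to a geodesic $\gamma$. In the coordinates of $\gamma$, we get $\XX+J+\theta^{1/\delta}\le Cb$ and $\int_s^\infty r\le Cb(s)^\delta$. Finally, \eqref{step2} at $s=s_0$ would give $e^{-aL_*(s_0)}=0$. So the signs alternate.

\medskip
{\bf Step 4: Asymptotics of the centers.} Now $F_i=e^{-a(\zeta_{i+1}-\zeta_i)}+O(\theta^2J)$, and the function $e=\theta^2J+r$ satisfies $\int_s^\infty e\le Cb(s)^\delta$. Summing \eqref{eqzeta}, we see that $\sum\zeta_i$ converges. We shift the parameter of $\gamma$ so that the limit is $0$. Then \eqref{quant} holds.

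Let $\beta_i=i(k-i)/2$ and $\xi_i=a(\zeta_{i+1}-\zeta_i)-a(\bar\zeta_{i+1}-\bar\zeta_i)$ for $1\le i\le k-1$. By \eqref{eqzeta} and \eqref{zbar},
\[
\dot\xi_i=\frac1s\big(2\beta_ie^{-\xi_i}-\beta_{i-1}e^{-\xi_{i-1}}-\beta_{i+1}e^{-\xi_{i+1}}-1\big)+O(e),
\]
where $\beta_0=\beta_k=0$ and $2\beta_i-\beta_{i-1}-\beta_{i+1}=1$. Hence $y_+=se^{\max\xi_i}$ and $y_-=se^{\min\xi_i}$ satisfy
\[
\dot y_+\le1+Cey_+,\qquad\dot y_-\ge1-Cey_-
\]
almost everywhere. Since $e$ is integrable, $\limsup y_+/s\le1\le\liminf y_-/s$. Thus all the $\xi_i$ tend to $0$, and $d(z_i(s),\gamma(\bar\zeta_i(s)))\to0$. As $\|q\|_H^2\le C\NN\to0$, \eqref{profile} holds with $\gamma_x=\gamma$.
\end{proof}

\section{The size of the exceptional set}\label{secdim}

In this section, we prove the bound on $\Sigma$ in Theorem \ref{th1}. We first compare the similarity variables at two nearby points.

\begin{lem}[Change of vertex]\label{vertex}
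Let $x_n,x_n'$ be bounded sequences. Assume that
\[
\eta_{x_n}(s_n)\to0,\qquad v_{x_n}(s_n)\circ\Lambda_n\rightharpoonup V\text{ in }H,\qquad Z_n:=e^{s_n}\Lambda_n^{-1}(Y_{x_n'}-Y_{x_n})\to Z.
\]
Then $V$ is stationary, and its self-similar extension $U$ has the following properties.\\
(i) Let $\Omega\subset\CC(0)\cap\CC(Z)$ be compact. Let $\Omega_n$ be the region $Y_{x_n}+e^{-s_n}\Lambda_n\Omega$, written in the variables of $v_{x'_n}$. Then $s=s_n+O(1)$ on $\Omega_n$, and
\[
\int_\Omega(Z\cdot\partial U)^2\tau_Z^{2\alpha-2}dX\le\liminf_{n\to\infty}\iint_{\Omega_n}\dot v_{x_n'}^2.
\]
(ii) For all $\lambda>0$, the integral of $|U|^{p+1}\tau_Z^{2\alpha}$ over $\CC(0)\cap\CC(Z)\cap\{\lambda<\tau_Z<2\lambda\}$ is at most $C$.\\
(iii) If also $\eta_{x_n'}(s_n)\to0$, then $Z$ is an invariant direction of $V$.
\end{lem}
\begin{proof}
$V$ is stationary because $I'(v_{x_n}(s_n))\to0$. The functions $u_n(X)=e^{-as_n}\tilde u(Y_{x_n}+e^{-s_n}\Lambda_nX)$ satisfy
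\[
u_n(-e^{-s}\omega)=e^{as}v_{x_n}(s_n+s,\Lambda_n\omega),\qquad u_n(Z_n-e^{-s}\omega)=e^{as}v_{x'_n}(s_n+s,\Lambda_n\omega).
\]
Since $\dot v_{x_n}\to0$ uniformly on $[s_n/2,\infty)$, the first identity and Proposition \ref{bound} give $u_n\rightharpoonup U$ in $H^1_{\rm loc}(\CC(0))$. By homogeneity, $(X-Z)\cdot\partial U+aU=-Z\cdot\partial U$. So (i) and (ii) follow from the second identity, \eqref{change}, Proposition \ref{bound} and weak lower semicontinuity.

In case (iii), item (i) gives $Z\cdot\partial U=0$ on $\CC(0)\cap\CC(Z)$. This function is homogeneous, and every ray of $\CC(0)$ meets $\CC(Z)$. So it vanishes on $\CC(0)$.
\end{proof}

For $z\in\HH$, the Euclidean norm in the rest frame of $z$ is
\[
|Z|_z=\big(\la Z,Z\ra+2\la Z,z\ra^2\big)^{1/2}.
\]
Thus $|Z|_{\Lambda o}=|\Lambda^{-1}Z|$ and $|Z|_{z'}\le e^{d(z,z')}|Z|_z$. The relevant frames at $(x,s)$ form the bounded set
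\[
K_x(s)=\big\{z\in\HH\ \big|\ \|v_x(s)\|_{L^{p+1}(B(z,1))}\ge\mu\big\}.
\]

\begin{lem}[Slow motion of the frames]\label{slow}
There is $R_0>0$ with the following property. For each $S>0$, if $\eta_x(s)$ is small enough, then $K_x(s)\neq\emptyset$ and every point of $K_x(s+S)$ is within distance $R_0$ of $K_x(s)$.
\end{lem}
\begin{proof}
The first assertion follows from Lemma \ref{PS} and Proposition \ref{nondeg}. Consider the stationary $V$ which obey the bound of Proposition \ref{bound} and satisfy $\|V\|_{L^{p+1}(B(o,1))}\ge\mu$. They form a weakly compact set. So there is $R_0$ such that each of them satisfies $\|V\|_{L^{p+1}(B(z,1))}>2\mu$ for some $z\in B(o,R_0)$.

Now let $\eta_{x_n}(s_n)\to0$ and $\Lambda_no\in K_{x_n}(s_n+S)$. Along a subsequence, $v_{x_n}(s_n+S)\circ\Lambda_n$ and $v_{x_n}(s_n)\circ\Lambda_n$ converge in $L^{p+1}_{\rm loc}$ to the same such $V$. Hence $\Lambda_nz\in K_{x_n}(s_n)$ for large $n$.
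\end{proof}

\begin{prop}[Dimension of the exceptional set]\label{dim}
We have $\dim\Sigma\le N-2$, and $\Sigma$ is at most countable if $N=2$.
\end{prop}
\begin{proof}
By Proposition \ref{rigid}, $\Sigma$ is contained in the union over $l\in\mathbb N^*$ of the sets
\[
\Sigma_l=\{|x|\le l\mid\Xi(v_x(s))\ge1/l\text{ for all }s\ge l\}.
\]
Fix $l$ and $S>R_0$, and let $\lambda=\frac14e^{-S-R_0}$. Let $\eta>0$ be small in terms of $l$ and $S$. The set $\Sigma_l$ is the union, over the integers $s_0\ge l$, of $\Sigma_{l,s_0}=\{x\in\Sigma_l\mid\eta_x(s_0)\le\eta\}$.

We identify $x$ with $Y_x$. For a non-empty $B\subset\Sigma_{l,s_0}$ and $s\ge s_0$, we define a norm on $\R^{1+N}$ by
\[
\|Z\|_{B,s}=\sup\{|Z|_z\mid z\in K_x(s),\ x\in B\}.
\]
We say that $B$ is \emph{$s$-small} if its diameter for this norm is at most $e^{-s}$. By Lemma \ref{slow},
\begin{equation}\label{norms}
\|\cdot\|_{B',s+S}\le e^{R_0}\|\cdot\|_{B,s}\qquad\text{for }B'\subset B.
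\end{equation}

\begin{cli}\label{claim}
If $\eta$ is small enough, every $s$-small set $B$ lies within $\|\cdot\|_{B,s}$-distance $\lambda e^{-s}$ of an affine subspace of dimension $N-2$.
\end{cli}
\begin{proof}
Otherwise, there is a sequence of counterexamples with $\eta\to0$. We omit its index and pass to subsequences freely. Choose $x_0,\dots,x_{N-1}\in B$, each at distance at least $\lambda e^{-s}$ from the affine span of the previous ones. Let $W_m=e^s(Y_{x_m}-Y_{x_0})$, and $W(h)=\sum_{m=1}^{N-1}h_mW_m$ for $h\in\R^{N-1}$. Then
\[
c_\lambda|h|\le\|W(h)\|_{B,s}\le C|h|.
\]

We first show that $\la W(h),W(h)\ra\ge c|h|^2$, with $c>0$ independent of the index. Take any sequence of unit vectors $h$. Choose $x\in B$ and $\Lambda$ with $\Lambda o\in K_x(s)$ and $|\Lambda^{-1}W(h)|\ge c_\lambda/2$. Then $v_x(s)\circ\Lambda\rightharpoonup V\ne0$. The vectors $e^s\Lambda^{-1}(Y_{x_m}-Y_x)$ are bounded, since $B$ is $s$-small. By Lemma \ref{vertex}(iii), their limits are invariant directions of $V$. So $\Lambda^{-1}W(h)$ tends to a non-zero invariant direction. By Proposition \ref{stat}(iii), $\la W(h),W(h)\ra$ has a positive limit, as required.

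Next, apply Lemma \ref{PS} to $v_{x_0}(s)$. There is at least one profile, by Proposition \ref{nondeg}. Translating the profiles, we may assume that $\Lambda_jo\in K_{x_0}(s)$ for each $j$. The vectors $\Lambda_j^{-1}W_m$ are then bounded. Their limits are invariant directions of $V^j$, and they are independent because their Gram matrix for $\la\cdot,\cdot\ra$ is positive definite. By Proposition \ref{stat}(iii), $V^j\circ\Lambda_j^{-1}=\pm Q_{z_j}$, with $\la z_j,W_m\ra\to0$ for all $m$.

The Gram matrix of the $W_m$ is uniformly positive definite. So every $z_j$ is at distance $o(1)$ from the geodesic $\HH\cap\{W_1,\dots,W_{N-1}\}^\perp$. Hence $\Xi(v_{x_0}(s))\to0$, which contradicts $x_0\in\Sigma_l$.
\end{proof}

By the claim, an $s$-small set $B$ is the union of at most $(C_N/\lambda)^{N-2}$ subsets of $\|\cdot\|_{B,s}$-diameter at most $4\lambda e^{-s}$. Here $C_N$ does not depend on the norm. By \eqref{norms}, these subsets are $(s+S)$-small.

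The sets $K_x(s_0)$ lie in a fixed ball of $\HH$, so $\Sigma_{l,s_0}$ is a finite union of $s_0$-small sets. By Lemma \ref{slow}, $K_x(s_0+jS)\subset B(o,C(s_0)+jR_0)$. So an $(s_0+jS)$-small set has Euclidean diameter at most $C(s_0)e^{-j(S-R_0)}$. Iterating the subdivision, we obtain
\[
\dim\Sigma_{l,s_0}\le\frac{(N-2)\big(S+R_0+\log4C_N\big)}{S-R_0}.
\]
The same bound holds for $\Sigma_l$, and we let $S\to\infty$. If $N=2$, no subdivision is needed. Each $s_0$-small set is then $(s_0+jS)$-small for all $j$, so it is a single point.
\end{proof}

\section{Geometry of the blow-up surface}\label{secgeo}

In this section, we move the vertex near a point of $\MM_k$ and count the energy which is lost. The idea that solitons disappear when the vertex moves comes from \cite{MZ12b}.

Let $U_0=\kappa_0(-X^0)^{-a}$ be the self-similar extension of $Q_o$, and set
\[
\mathcal D(Z)=2\alpha\int_{\CC(0)\cap\CC(Z)}(Z\cdot\partial U_0)^2\tau_Z^{2\alpha-2}dX.
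\]

\begin{lem}[Loss of a soliton]\label{loss}
(i) If $Z^0\ne0$, then $\mathcal D(Z)>0$. If $Z$ is null and $Z^0<0$, then $\mathcal D(Z)=E_0$.\\
(ii) If $V=\pm Q_o$ in Lemma \ref{vertex}, then $Z$ cannot be null with $Z^0>0$.
\end{lem}
\begin{proof}
(i) The first assertion is clear. In the second case, $\CC(Z)\subset\CC(0)$. In the variables with vertex $Z$, $U_0$ becomes $\kappa_0(\omega^0+|Z^0|e^s)^{-a}$. This solves \eqref{eqv} with $g=0$, and goes from $(Q_o,0)$ to $(0,0)$ in $H\times L^2$. By \eqref{change} and \eqref{dE}, $\mathcal D(Z)=E_0$.

(ii) Otherwise, for small $t>0$, $\tau_Z^2$ is comparable to $t$ on the set $\{-2t<X^0<-t,\ |\vec X|<t/2\}$. The integral of $U_0^{p+1}\tau_Z^{2\alpha}$ over this set is at least $ct^{-\alpha}$. As $t\to0$, this contradicts Lemma \ref{vertex}(ii).
\end{proof}

\subsection*{Proof of Theorems \ref{th1} and \ref{th2}}

{\bf Step 1: The tangent cone.} Let $x\in\MM_k$, $\gamma=\gamma_x$, and $x_n\to x$ with $x_n\ne x$. Set $Z_n=Y_{x_n}-Y_x$, and assume that $Z_n/|Z_n|\to Z$. Since $\bar\zeta_i(s)=O(\log s)$, there are times $s_{i,n}\sim-\log|Z_n|$ such that
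\[
e^{s_{i,n}}|Z_n|_{z_{i,n}}=1,\qquad\text{where }z_{i,n}=\gamma(\bar\zeta_i(s_{i,n})).
\]
Choose $\Lambda_{i,n}$ with $\Lambda_{i,n}o=z_{i,n}$. Along a subsequence, $e^{s_{i,n}}\Lambda_{i,n}^{-1}Z_n$ tends to a unit vector $\hat Z_i$, and
\[
\hat Z_i^0=-\lim\frac{\la Z_n,z_{i,n}\ra}{|Z_n|_{z_{i,n}}},\qquad\la\hat Z_i,\hat Z_i\ra=\lim\frac{\la Z_n,Z_n\ra}{|Z_n|_{z_{i,n}}^2}.
\]
For each $i$, Lemma \ref{vertex} applies to the pair of points $(x,x_n)$, with $V=\pm Q_o$. The regions $\Omega_n$ obtained for different $i$ are disjoint for large $n$, because $d(z_{i,n},z_{j,n})\to\infty$. For fixed $s$, \eqref{dE} and \eqref{gdecay} give
\begin{equation}\label{balance}
\Theta(x_n)=E_{x_n}(s)-2\alpha\int_s^\infty\|\dot v_{x_n}\|_2^2+O(e^{-s}).
\end{equation}
We let $n\to\infty$, then $s\to\infty$. By Lemma \ref{vertex}(i) and Proposition \ref{nondeg},
\begin{equation}\label{count}
E_0\le kE_0-\sum_{i=1}^k\mathcal D(\hat Z_i).
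\end{equation}

If $k=1$, this forces $\hat Z_1^0=0$, that is $\la Z,\gamma(0)\ra=0$. So $T$ is differentiable at $x$, with $\nabla T(x)=\vec\gamma(0)/\gamma^0(0)$. This vector has length less than $1$, so $x\in\RR$.

If $k\ge2$, write $\gamma(\zeta)=e^\zeta\ell_++e^{-\zeta}\ell_-$, where $\ell_\pm$ is a positive multiple of $(1,e_\pm)$. Suppose that $\la Z,\ell_+\ra\neq0$, and let $i>\frac{k+1}2$. Then $|\la Z_n,z_{i,n}\ra|/|Z_n|\to\infty$. So $\hat Z_i$ is null, and $\hat Z_i^0$ has the sign of $-\la Z,\ell_+\ra$. The same holds for $\ell_-$ and $i<\frac{k+1}2$. By Lemma \ref{loss}(ii), $\la Z,\ell_\pm\ra\ge0$.

Suppose that both numbers are positive. Then $\mathcal D(\hat Z_i)=E_0$ for $i\neq\frac{k+1}2$. If $k$ is odd, the middle soliton is centered at $\gamma(0)$ and $\la Z,\gamma(0)\ra>0$, so its term is positive too. This contradicts \eqref{count}. Hence $Z^0=\min(e_+\cdot\vec Z,e_-\cdot\vec Z)$, which proves \eqref{corner}.

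Taking $h$ in the direction $-e_+$ in \eqref{corner}, we see that $x\in\SS$. With Proposition \ref{dim}, this proves Theorem \ref{th1}.

\medskip
{\bf Step 2: Continuity of the parameters.} Let $x_n\to x$, with all these points in $\MM_k$, and let $\eta\le\eta_0$. By \eqref{unif}, there is $s_0$ such that Proposition \ref{rigid} applies to $x$, and to $x_n$ for large $n$. The modulation centers of $v_{x_n}(s_0)$ converge to those of $v_x(s_0)$, with the same signs. After reversing $\gamma_{x_n}$ if needed, the labels agree as well.

For $k=1$, \eqref{quant} gives $d(\gamma_{x_n}(0),\gamma_x(0))\le C\eta^\delta$ for large $n$. For $k\ge2$, it gives $d(\gamma_{x_n}(\zeta),\gamma_x(\zeta))\le C\eta^\delta$ at $\zeta=\zeta_1(s_0)$ and $\zeta=\zeta_k(s_0)$. By convexity, this holds for $|\zeta|\le1$. As $\eta$ is arbitrary, the continuity statements follow.

By Lemma \ref{PS} and Propositions \ref{stat}(i), \ref{nondeg} and \ref{rigid},
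\begin{equation}\label{M1}
\MM_1=\{x\mid\Theta(x)<2E_0\}.
\end{equation}
This set is open by semicontinuity, which completes the proof of item (i).

\medskip
{\bf Step 3: $\MM_k$ is locally closed.} Let $k\ge2$ and $x\in\MM_k$. By \eqref{unif}, there are $s_0$ and a closed ball $B$ centered at $x$ such that $\eta_y(s_0)\le\eta_0$ for all $y\in B\cap\MM_k$. By \eqref{quant}, $\XX_y(s)\le C/(s-s_0)$, so $\eta_y(s)\to0$ uniformly in these $y$. Using \eqref{quant} again, we get $\Xi(v_y(s))\to0$ and $\|v_y(s)\|_H^2\to k\|Q_o\|_H^2$, uniformly. Both limits pass to the closure of $B\cap\MM_k$. By Proposition \ref{rigid}, $B\cap\MM_k$ is closed. Shrinking $B$, we may orient $\gamma_y$ continuously on it.

\medskip
{\bf Step 4: The chords of $\MM_k$.} Let $x_n\ne x_n'$ be points of $B\cap\MM_k$, both tending to $y$, and let $Z_n=Y_{x_n'}-Y_{x_n}$. Let $z_n(s)$ be the $k$-th modulation center of $v_{x_n}(s)$. It stays bounded on bounded time intervals, uniformly in $n$. For fixed $n$, $d(z_n(s),o)=O(\log s)$. So there is $s_n\to\infty$ with $e^{s_n}|Z_n|_{z_n}=1$, where $z_n=z_n(s_n)$.

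Lemma \ref{vertex}(iii) applies with $\Lambda_no=z_n$ and $V=\pm Q_o$. An invariant direction of $Q_o$ has no time component, so $\la Z_n,z_n\ra=o(|Z_n|_{z_n})$. By the definition of $|\cdot|_{z_n}$, this implies $|Z_n|_{z_n}\le2|Z_n|$. Thus $\la Z_n,z_n\ra=o(|Z_n|)$.

By \eqref{quant}, $z_n$ is at distance $o(1)$ from $\gamma_{x_n}(\zeta)$ for some $\zeta=\zeta(n)\to+\infty$. By Step 2, $z_n/z_n^0\to(1,e_+(y))$. Hence $\la Z_n,(1,e_+(y))\ra=o(|Z_n|)$. Using the first center, we get the same for $e_-$. Subtracting, we obtain
\[
(e_+-e_-)(y)\cdot(x_n'-x_n)=o(|x_n'-x_n|).
\]
We conclude as Caffarelli does for the obstacle problem \cite{C}. Whitney's extension theorem applies on the compact set $B\cap\MM_k$. It gives $\Phi\in C^1(\R^N)$ with $\Phi=0$ and $\nabla\Phi=e_+-e_-\ne0$ on this set. Near $x$, $\{\Phi=0\}$ is the required hypersurface.\qed

\subsection*{Proof of Theorem \ref{th3}}

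{\bf Step 1: The points near $x_0$.} We claim that a neighborhood of $x_0$ is contained in $\MM_1\cup\MM_2$. By \eqref{M1}, it is enough to consider $x_n\to x_0$ with $\Theta(x_n)\ge2E_0=\Theta(x_0)$. By \eqref{unif}, there is $s_0$ such that, for large $n$, $\eta_{x_n}(s_0)$ is small and $v_{x_n}$ is modulated at $s_0$ with two solitons. Two centers always lie on a geodesic, so Lemma \ref{aligned} gives $J+\|q\|_H^2\le C\NN$ as long as the modulation holds. Therefore it holds for all $s\ge s_0$, and $\Xi(v_{x_n}(s))\to0$. By Proposition \ref{rigid}, $x_n\in\MM_2$.

\medskip
{\bf Step 2: Both signs occur.} Let $\sigma_1=-\sigma_2$ be the signs of the two solitons at $x_0$. Fix $h$ with $e_-\cdot h<e_+\cdot h$, and let $x_n=x_0+h_n$, where $h_n\to0$ are positive multiples of $h$. We show that $x_n\in\MM_1$, with sign $\sigma_1$, for large $n$. We use the notation of Step 1 of the previous proof, and set $s_n=s_{2,n}$.

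By \eqref{corner}, $\la Z,\ell_-\ra=0<\la Z,\ell_+\ra$. So $\mathcal D(\hat Z_2)=E_0$. Let $\beta>0$ be small. By \eqref{dE} and Lemma \ref{vertex}(i), there is $S$ such that $E_{x_n}(s)\le E_0+\beta$ for all $s\ge s_n+S$, if $n$ is large. Thus $x_n\in\MM_1$.

By \eqref{balance}, $\|\dot v_{x_n}\|_2\le C\sqrt\beta$ at some time of $[s_n+S,s_n+S+1]$. So $\XX_{x_n}(s_n+S+1)\le C\sqrt\beta$. By Proposition \ref{lyap}(ii) and Lemma \ref{PS}, for all $s\ge s_n+S+2$, $v_{x_n}(s)$ is close in $H$ to a single soliton. By continuity in $s$, its sign is the sign of $x_n$.

On the other hand, let $z'_n=\gamma(\bar\zeta_1(s_n))$. Since $\bar\zeta_1=-\bar\zeta_2$ and $\la Z,\ell_-\ra=0$, we have $|Z_n|_{z_n'}=o(|Z_n|_{z_{2,n}})=o(e^{-s_n})$. So in the frame $\Lambda_no=z'_n$, the shift of the vertex tends to $0$. As in the proof of Lemma \ref{vertex}, $v_{x_n}(s_n+s,\Lambda_n\omega)\to\sigma_1Q_o(\omega)$ in the sense of distributions on $\R\times\HH$. Hence the sign of $x_n$ is $\sigma_1$. Replacing $h$ by $-h$, we obtain in the same way points with sign $\sigma_2$.

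\medskip
{\bf Step 3: Proof of (i).} By Theorem \ref{th2} and Step 1, $x_0$ has a neighborhood $O\subset\MM_1\cup\MM_2$ such that $O\cap\MM_2$ lies in a $C^1$ hypersurface which divides $O$ into two connected sides. If a point of this hypersurface were in $\MM_1$, then $O\cap\MM_1$ would be connected. The sign would be constant on it, contrary to Step 2. This proves (i).

\medskip
{\bf Step 4: Proof of (ii).} Let $u_n$ be solutions whose data converge to those of $u$, with blow-up times $T_n\le\infty$. By well-posedness, $\liminf T_n\ge T$, and $u_n\to u$ locally on $D$ in the energy norm, hence in $L^{2p}_{\rm loc}(D)$.

Suppose that $T_n(x)\ge T(x)+\varepsilon$ along a subsequence. Apply Proposition \ref{bound} to $u_n$ with the vertex $Y=Y_x+(\varepsilon,0)$. On $\CC(Y_x)\cap\{t\ge0\}$, we have $\varepsilon\le\tau_Y\le C$. By \eqref{change}, $\int_{\CC(Y_x)}|\tilde u_n|^{p+1}$ is bounded. Fatou's lemma gives $P(x)<\infty$, which contradicts Proposition \ref{nondeg}. So $T_n\to T$, locally uniformly.

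It follows that $(v_x,\dot v_x)(s)$ and $\FF_x(s)$ are jointly continuous in $x$ and in the data. Hence the semicontinuity of $\Theta$, property \eqref{unif}, the local constancy of the sign, and Step 1 all hold jointly, with the same proofs. So for $B$ small and data close enough, $B\subset\MM_1\cup\MM_2$. Moreover, two fixed points of $B\cap\MM_1$ with opposite signs stay in $\MM_1$ and keep their signs. Since $B$ is connected, $B\cap\MM_2\ne\emptyset$. We conclude by applying (i) and Theorem \ref{th1} to the perturbed solution.\qed

\appendix
\section{Dynamics of equation \eqref{eqv} near multi-solitons}\label{appdyn}

This appendix contains the proof of Proposition \ref{param}. We write $Q_i=Q_{z_i}$, and we decrease $\delta>0$ from line to line. The first two derivatives of $Q_z$ with respect to $z$ are bounded by $CQ_z$.

Let $\mathsf q=\kappa_0\cosh^{-a}$ on $\R$. Let $\varrho$ be the distance to the geodesic through $z_i$ and $z_j$, and let $\zeta$ be the position of the projection on it, with origin at $z_i$. Then $Q_i=(\cosh\varrho)^{-a}\mathsf q(\zeta)$ and $Q_j=(\cosh\varrho)^{-a}\mathsf q(\zeta-d_{ij})$. The volume element is $\cosh\varrho\,\sinh^{N-2}\!\varrho\,d\varrho\,d\zeta\,d\vartheta$, with $\vartheta\in S^{N-2}$. So for $\beta\ge\beta'>0$ with $\beta+\beta'\ge2$,
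\begin{equation}\label{overlap}
\int_\HH Q_i^\beta Q_j^{\beta'}=C_{\beta+\beta'}\int_\R\mathsf q(\zeta)^\beta\mathsf q(\zeta-d_{ij})^{\beta'}d\zeta\le C(1+d_{ij})e^{-a\beta'd_{ij}},
\end{equation}
and the factor $1+d_{ij}$ can be omitted if $\beta>\beta'$. Here $C_m=|S^{N-2}|\int_0^\infty\cosh^{1-am}\sinh^{N-2}$, which is finite for $m\ge2$ because $\alpha>0$. Expressing $C_m$ with the Beta function gives $C_{p+1}/C_2=\alpha/a$. In the rest of this appendix, $\beta=\min(2,\frac{p+1}2)>1$ and $\beta'=\min(1,\frac p2)>\frac12$.

\medskip
{\bf Part 1: Proof of \eqref{estq}.} Let $\mathcal W=f(R)-\sum\sigma_jf(Q_j)=-I'(R)$. Expanding at each point around the largest $Q_j$, we find $|\mathcal W|\le C\sum_{j\ne l}Q_j^{p-\beta'}Q_l^{\beta'}$. By \eqref{overlap},
\begin{equation}\label{W}
\|\mathcal W\|_{H^*}\le C\|\mathcal W\|_{(p+1)/p}\le CJ^{\frac12+\delta}.
\end{equation}
Similarly, $\big||R|^{p+1}-\sum Q_j^{p+1}\big|\le C\sum_{j\ne l}Q_j^pQ_l$, so $I(R)=kE_0+O(J)$. The bound on $I(v)$ follows by Taylor's formula.

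For $J$ small and any $q\in H$, we have
\[
\|q\|_H\le C\|Aq-f'(R)q\|_{H^*}+C\max_{i,\ |\xi|=1}|(q,\psi_{z_i,\xi})|.
\]
Indeed, otherwise there is a sequence with $\|q\|_H=1$ along which $J$ and the right side tend to $0$. In the frame of each $z_i$, the weak limit of $q$ is in the kernel of $A-f'(Q_o)$ and is orthogonal to it, by Proposition \ref{stat}(ii). So it vanishes. Then $\int f'(R)q^2\to0$, and $\|q\|_H\to0$, a contradiction.

Now $I'(v)=-\mathcal W+Aq-f'(R)q+O(\|q\|_H^{\min(p,2)})$ in $H^*$. By \eqref{ortho}, $|(q,\psi_{z_i,\xi})|\le C\NN|\xi|$. With \eqref{W}, this gives the bound on $q$.

\medskip
{\bf Part 2: Proof of \eqref{estforce}.} Fix $i$ and $\psi=\psi_{z_i,\xi}$ with $|\xi|=1$. Let $R'=R-\sigma_iQ_i$ and $S=\sum_{j\ne i}Q_j$. Since $A\psi=f'(Q_i)\psi$,
\[
(I'(v),\psi)=-\int f'(Q_i)R'\psi-\int\mathcal B\psi,\qquad\mathcal B=f(v)-\sum_j\sigma_jf(Q_j)-f'(Q_i)(R'+q).
\]
Where $S\le Q_i$, we use $|f(Q+h)-f(Q)-f'(Q)h|\le C(Q^{p-2}h^2+1_{p>2}|h|^p)$, valid for $Q>0$. This gives
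\[
Q_i|\mathcal B|\le C\big(Q_i^{p+1-\beta}S^\beta+Q_i^{p-1}q^2+|q|^{p+1}\big).
\]
Where $S>Q_i$, we have $|\mathcal B|\le|\mathcal W|+C(S^{p-1}|q|+|q|^p+Q_i^{p-1}S)$, so
\[
Q_i|\mathcal B|\le(Q_iS)^{1/2}|\mathcal W|+C\big(Q_i^{\beta'}S^{p-\beta'}|q|+|q|^{p+1}+Q_i^\beta S^{p+1-\beta}\big).
\]
By \eqref{overlap}, $\|(Q_iS)^{1/2}\|_{p+1}\le CJ^{1/2}|\log J|$ and $\|Q_i^{\beta'}S^{p-\beta'}\|_{(p+1)/p}\le CJ^{\frac12+\delta}$. With \eqref{W} and \eqref{estq}, we obtain $|\int\mathcal B\psi|\le C(J^{1+\delta}+\NN^2)$.

For the main term, $\int f'(Q_i)\psi Q_j$ is the derivative with respect to $z_i$, in the direction $\xi$, of $\int Q_i^pQ_j=:\mathcal I(d_{ij})$. It equals $-\mathcal I'(d_{ij})\la n_{ij},\xi\ra$. We have $\mathsf q'(\zeta)=a2^a\kappa_0e^{a\zeta}(1+O(e^\zeta))$ on $\R$ and $ap=a+2$. Also, $\mathsf q^p=a^2\mathsf q-\mathsf q''$ gives $\int\mathsf q^pe^{a\zeta}=2a2^a\kappa_0$. By \eqref{overlap},
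\[
\mathcal I'(d)=-c_*e^{-ad}(1+O(e^{-d})),\qquad c_*=2a^24^a\kappa_0^2\,C_{p+1}.
\]
Therefore
\begin{equation}\label{force}
\sigma_i(I'(v),\psi)=-c_*\sum_{j\ne i}\sigma_i\sigma_je^{-ad_{ij}}\la n_{ij},\xi\ra+O(J^{1+\delta}+\NN^2),
\end{equation}
and \eqref{estforce} follows.

\medskip
{\bf Part 3: Proof of \eqref{estz}.} By \eqref{eqv}, $\frac d{ds}(v+\frac1{2\alpha}\dot v)=\frac1{2\alpha}(g-I'(v))$. By rotation invariance, $(\psi_{z,\xi},\psi_{z,\xi'})=c_0\la\xi,\xi'\ra$, with $c_0=C_2\int\mathsf q'^2$. For $i\neq j$ and unit vectors, $(\psi_{z_i,\xi},\psi_{z_j,\xi'})=O(J^{1/2})$. We differentiate \eqref{ortho}, with a unit vector $\xi$ parallel along $z_i(s)$, and use \eqref{estq}:
\[
c_0\la\dot z_i,\xi\ra=-\frac{\sigma_i}{2\alpha}(I'(v)-g,\psi_{z_i,\xi})+O\Big((\NN+J^{1/2})\max_j|\dot z_j|\Big).
\]
With \eqref{force}, this first gives $|\dot z_j|\le C(J+r)$. It then gives \eqref{estz}, since $c_*/(2\alpha c_0)=a4^a\kappa_0^2/\int\mathsf q'^2=c_1$.\qed

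\section{Stationary solutions}\label{appstat}

This appendix contains the proof of Proposition \ref{stat}. Let $m=a(a+1-N)>-\frac{(N-1)^2}4$.

\medskip
{\bf Proof of (i).} We use two results of Mancini and Sandeep \cite{MS}, valid for such $m$ and for Sobolev subcritical $p$. Every positive stationary solution is radial about some point, and the infimum of $\|V\|_H/\|V\|_{p+1}$ is attained. Their uniqueness theorem has a restriction when $N=2$, so we prove uniqueness directly, with an auxiliary function in the spirit of Obata \cite{O}.

Let $V(r)>0$ be radial and stationary. The energy $\frac12V'^2-\frac m2V^2+\frac1{p+1}V^{p+1}$ decreases to $0$, so it is non-negative. Hence $V''<0$ at every critical point, and $V'<0$ for $r>0$. The limiting linear equation at infinity has the exponents $-a$ and $a+1-N$. Only the first is compatible with $V\in L^2$, so $V'/V\to-a$.

The function $\varphi=V^{-1/a}$ thus satisfies $\varphi'>0$ and $\varphi'/\varphi\to1$. Its equation reads
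\[
\varphi''+(N-1)\coth r\,\varphi'-N\varphi=(a+1)\mathsf P,\qquad\mathsf P=\frac1\varphi\Big(\varphi'^2-\varphi^2+\frac1{a(a+1)}\Big).
\]
Let $\mathsf Y=\varphi''-\coth r\,\varphi'$, so that $\mathsf Y(0)=0$, and let $b=2\alpha+1$. We have $(\varphi\mathsf P)'=2\varphi'(\varphi''-\varphi)$, $(\coth r\,\varphi'-\varphi)'=\coth r\,\mathsf Y$ and $N(\varphi''-\varphi)=(a+1)\mathsf P+(N-1)\mathsf Y$. It follows that
\[
\mathsf P'=\frac{\varphi'}{N\varphi}\big(b\mathsf P+2(N-1)\mathsf Y\big),\qquad\mathsf Y'+N\coth r\,\mathsf Y=(a+1)\mathsf P'.
\]
Suppose that $\mathsf P(0)\ne0$. Then $\mathsf P$ and $\mathsf Y$ have the sign of $\mathsf P(0)$ for all $r>0$. The system then shows that $\mathsf G=(a+1)\mathsf P+(N-1)\mathsf Y$ satisfies $\mathsf G'/\mathsf G\to b>1$. But $\mathsf G=N(\varphi''-\varphi)=O(\varphi)$ and $\varphi'/\varphi\to1$, a contradiction. So $\mathsf P(0)=0$. This means $V(0)=\kappa_0$, and $V=Q_o$.

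Thus the stationary solutions of one sign are the $\pm Q_z$. Also, $E_0$ is the minimum of $I$ over all $V\ne0$ with $\|V\|_H^2=\|V\|_{p+1}^{p+1}$. If a stationary $V$ changes sign, its positive and negative parts both satisfy this constraint. So $I(V)\ge2E_0$.

\medskip
{\bf Proof of (ii).} Take $z=o$, and write $\phi=(\omega^0)^{-a}w(y)$ with $y=\vec\omega/\omega^0$. The equation $A\phi=f'(Q_o)\phi$ becomes
\[
-\mathcal Lw=(2a+2)w,\qquad\mathcal L=\Delta-(y\cdot\nabla)^2-(2a+1)\,y\cdot\nabla.
\]
The operator $\mathcal L$ is symmetric for the weight $(1-|y|^2)^\alpha$ on the unit ball, and it does not raise the degree of a polynomial. So the orthogonal polynomials of degree $j$ are eigenfunctions of $-\mathcal L$, with eigenvalue $j(j+2a+1)$. They are complete, and they correspond to elements of $H$. Testing the equation against them, we see that $w$ is linear. Linear functions correspond to the $\psi_{o,\xi}$.

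\medskip
{\bf Proof of (iii).} Let $Z\ne0$ be an invariant direction with $\la Z,Z\ra\le0$. We may take $Z^0>0$. Let $\Omega\subset\CC(0)$ be compact. As $\lambda\to\infty$, the values of $\tau_0$ on $\Omega-\lambda Z$ are all comparable to a number $\tau_\lambda\to\infty$. By \eqref{change},
\[
\int_\Omega|U|^{p+1}=\int_{\Omega-\lambda Z}|U|^{p+1}\le C(\Omega)\,\tau_\lambda^{-2\alpha}\|V\|_{p+1}^{p+1}\to0.
\]
So $V=0$, a contradiction.

If there are $N-1$ independent invariant directions, they therefore span a space-like subspace. Its orthogonal plane meets $\HH$ in a geodesic $\gamma$, and $U$ depends only on the projection on this plane. In the coordinates $(\varrho,\zeta)$ of Appendix \ref{appdyn}, homogeneity gives $V=(\cosh\varrho)^{-a}V_1(\zeta)$. Here $V_1\in H^1(\R)$ solves $V_1''-a^2V_1+f(V_1)=0$. Hence $V_1=\pm\mathsf q(\cdot-\zeta_0)$, and $V=\pm Q_{\gamma(\zeta_0)}$.\qed

\begin{thebibliography}{99}\small
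\bibitem{A} S. Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, 1995.
\bibitem{AM} C. Antonini, F. Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation, Int. Math. Res. Not. (2001).
\bibitem{AJZ} A. Azaiez, J. Jendrej, H. Zaag, Scalar behavior for a complex multi-soliton arising in blow-up for a semilinear wave equation, arXiv:2501.04505.
\bibitem{BS} M. Bhakta, K. Sandeep, Poincar\'e--Sobolev equations in the hyperbolic space, Calc. Var. PDE 44 (2012).
\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, Long time dynamics for damped Klein--Gordon equations, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem{C} L. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998).
\bibitem{CF} L. Caffarelli, A. Friedman, The blow-up boundary for nonlinear wave equations, Trans. Amer. Math. Soc. 297 (1986).
\bibitem{CN} J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013).
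\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{CMYZ} R. C\^ote, Y. Martel, X. Yuan, L. Zhao, Description and classification of 2-solitary waves for nonlinear damped Klein--Gordon equations, Comm. Math. Phys. 388 (2021).
\bibitem{CZ} R. C\^ote, H. Zaag, Construction of a multisoliton blowup solution to the semilinear wave equation in one space dimension, Comm. Pure Appl. Math. 66 (2013).
\bibitem{F} H. Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, Bull. Amer. Math. Soc. 76 (1970).
\bibitem{HZ} M.A. Hamza, H. Zaag, Prescribing the center of mass of a multi-soliton solution for a perturbed semilinear wave equation, arXiv:1902.05051.
\bibitem{HJ} A. Haraux, M.A. Jendoubi, Convergence of bounded weak solutions of the wave equation with dissipation and analytic nonlinearity, Calc. Var. PDE 9 (1999).
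\bibitem{I} K. Ishizuka, Long-time asymptotics of 3-solitary waves for the damped nonlinear Klein--Gordon equation, arXiv:2503.14889.
\bibitem{KL} I. Kadar, W. Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.
\bibitem{L} H.A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{MS} G. Mancini, K. Sandeep, On a semilinear elliptic equation in $\HH^n$, Ann. Sc. Norm. Super. Pisa (5) 7 (2008), 635--671.
\bibitem{MZ03} F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation, Amer. J. Math. 125 (2003).
\bibitem{MZ05} F. Merle, H. Zaag, On growth rate near the blowup surface for semilinear wave equations, Int. Math. Res. Not. (2005).
\bibitem{MZ07} F. Merle, H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, J. Funct. Anal. 253 (2007).
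\bibitem{MZ08} F. Merle, H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, Comm. Math. Phys. 282 (2008).
\bibitem{MZ11} F. Merle, H. Zaag, Blow-up behavior outside the origin for a semilinear wave equation in the radial case, Bull. Sci. Math. 135 (2011).
\bibitem{MZ12a} F. Merle, H. Zaag, Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension, Amer. J. Math. 134 (2012).
\bibitem{MZ12b} F. Merle, H. Zaag, Isolatedness of characteristic points at blowup for a 1-dimensional semilinear wave equation, Duke Math. J. 161 (2012).
\bibitem{MZ15} F. Merle, H. Zaag, On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations, Comm. Math. Phys. 333 (2015).
\bibitem{MZ16} F. Merle, H. Zaag, Dynamics near explicit stationary solutions in similarity variables for solutions of a semilinear wave equation in higher dimensions, Trans. Amer. Math. Soc. 368 (2016); arXiv:1309.7756.
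\bibitem{MZ18} F. Merle, H. Zaag, Blowup solutions to the semilinear wave equation with a stylized pyramid as a blowup surface, Comm. Pure Appl. Math. 71 (2018); arXiv:1610.05637.
\bibitem{O} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971).
\bibitem{T} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{Z} H. Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245.
\end{thebibliography}

\end{document}
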